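\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nklt}{Nklt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rational curves on numerically fibered manifolds]{Rational curves \\ on numerically fibered manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a projective manifold $X$ of dimension $n$ with finite fundamental group contains a rational curve as soon as it carries a real nef class $\alpha$ of numerical dimension $n-1$ with $K_X\cdot\alpha^{n-1}=0$. No fibration, no rationality of $\alpha$ and no condition on Chern classes is required. The same method produces a rational curve on every Calabi--Yau manifold whose Picard number exceeds its dimension, and on every Calabi--Yau manifold fibered over a curve or a surface.
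\end{abstract}

\maketitle

\section{Introduction}

Our first result is a numerical criterion for the existence of rational curves. We write $\nu(\alpha)$ for the numerical dimension of a nef class $\alpha$.

\begin{theorem}\label{thm:main}
Let $X$ be a projective manifold of dimension $n\ge2$ with finite fundamental group. Suppose that there is a nef class $\alpha\in N^1(X)_\R$ such that
$$
\nu(\alpha)=n-1\qquad\text{and}\qquad K_X\cdot\alpha^{n-1}=0.
$$
Then $X$ contains a rational curve.
\end{theorem}

The main theorem of Diverio, Fontanari and Martinelli \cite{DFM16} is the case where there is a morphism $f\colon X\to B$ of relative dimension one with $K_X\simeq f^*L$, and $\alpha$ is the pull-back of an ample class. Anella \cite{Ane18} extended it to klt varieties and, building on \cite{LP18}, to manifolds covered by elliptic curves. Broder and Campana \cite{BC24} treated Iitaka fibrations whose fibers are quotients of abelian varieties. All these results start from an actual family of tori.

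If $\alpha$ is rational, such a family is provided by abundance. For trivial $K_X$ and $c_2(X)\cdot\alpha^{n-2}\ne0$ this is a theorem of Koll\'ar \cite{Kol15}. In general it follows from the recent proof of the Generalised Abundance Conjecture in the preprint \cite{Ope26}, on which the present paper relies. The new content of Theorem \ref{thm:main} thus lies in the irrational classes. These cannot be avoided in applications, since the boundary points of the nef cone are found as roots of polynomials. They also need not be related to any fibration: a simple abelian variety with real multiplication satisfies all the hypotheses except the one on the fundamental group.

Call \emph{Calabi--Yau manifold} a projective manifold of positive dimension with trivial canonical bundle and finite fundamental group. Each of them is expected to contain a rational curve. We shall deduce Theorem \ref{thm:main} from a description of the nef cone of a possible counterexample. Let $V_X$ be the polynomial $\beta\mapsto\beta^n$ on $N^1(X)_\R$, and let $\rho(X)$ be the Picard number.

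\begin{theorem}\label{thm:core}
Let $X$ be a simply connected Calabi--Yau manifold of dimension $n$ without rational curves. Then $V_X$ has a factor
$$
\ell_1^3\cdots\ell_s^3\,q_1^2\cdots q_t^2
$$
which vanishes on the whole boundary of the nef cone, where the $\ell_i$ are rational linear forms and the $q_j$ are rational quadratic forms of rank at most four.

If moreover $X$ has no non-trivial fibration, then either $\rho(X)=1$, or $\rho(X)\le4$ and $V_X$ is proportional to a power of a quadratic form.
\end{theorem}

\begin{corollary}\label{cor:rho}
A Calabi--Yau manifold with $\rho(X)>\dim X$ contains a rational curve.
\end{corollary}

Criteria of this kind go back to Wilson \cite{Wil89} and to Heath-Brown and Wilson \cite{HBW92}, who treated threefolds with $\rho(X)>13$.

Our second application concerns fibrations. In \cite{DFM16} a rational curve is found on every Calabi--Yau manifold fibered in abelian varieties over a curve. We allow arbitrary fibers, and a base of dimension two.

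\begin{theorem}\label{thm:applic}
A Calabi--Yau manifold which admits a surjective morphism onto a projective curve or surface contains a rational curve.
\end{theorem}

Over a curve this can also be obtained by combining \cite{DFM16} with \cite{Ope26}. Over a surface one meets quadratic irrational classes, and Theorem \ref{thm:main} is needed.

\begin{corollary}\label{cor:five}
A Calabi--Yau manifold of dimension at most five contains a rational curve if it carries a nef line bundle which is neither ample nor numerically trivial. Every Calabi--Yau fivefold with $\rho(X)\ge2$ contains a rational curve.
\end{corollary}

For earlier work on the first assertion in dimension three, see \cite{Ogu93,DF14,LS22}.

\begin{remark}
We do not prove the full conjecture. By Theorem \ref{thm:core} and Lemma \ref{lem:fibers}, it is reduced to the two types of manifolds in the last sentence of Theorem \ref{thm:core}. We also do not know whether Theorem \ref{thm:main} extends to irrational classes with $\nu(\alpha)=n-2$ on Calabi--Yau manifolds, the obstacle being fourfolds for which $V_X$ is proportional to a square. An extension to $\nu(\alpha)=n-3$ would include all Calabi--Yau threefolds, by taking $\alpha=0$.
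\end{remark}

\subsection{Notation and conventions}

All varieties are complex. A \emph{fibration} is a surjective morphism $X\to B$ with connected fibers between normal projective varieties. It is \emph{non-trivial} if $0<\dim B<\dim X$. For $\alpha$ nef and $H$ ample, $\nu(\alpha)$ is the largest $m$ with $\alpha^m\cdot H^{n-m}>0$. Thus $n-\nu(\alpha)$ is both the multiplicity of $V_X$ at $\alpha$ and the order of $V_X(\alpha+tH)$ at $t=0$.

For a vector bundle $E$ and a real class $\beta$, we say that $E\langle\beta\rangle$ is nef, or ample, if $\xi+\beta$ is. Here $\xi=c_1(\OO(1))$ on the bundle $\PP(E)$ of one-dimensional quotients, and pull-backs are understood. The normalization of $Z$ is denoted by $Z^\nu$.

We use the following result only when the fundamental group is finite, so that numerical and $\Q$-linear equivalence agree.

\begin{theorem}[\cite{Ope26}]\label{thm:ab}
Let $(X,\Delta)$ be a projective klt $\Q$-pair with $K_X+\Delta$ pseudoeffective. Let $M$ be a nef $\Q$-Cartier divisor such that $K_X+\Delta+M$ is nef. Then $K_X+\Delta+M$ is numerically equivalent to a semiample $\Q$-divisor.
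\end{theorem}

We also use two theorems of Miyaoka \cite{Miy87}. If $K_X$ is trivial, then $T_X$ is semistable with respect to any $n-1$ ample classes, and $c_2(X)$ is non-negative on any product of $n-2$ nef classes.

\section{Proof of Theorem \ref{thm:main}}

In this section we derive Theorem \ref{thm:main} from Theorem \ref{thm:core}. The two lemmas below will also be used later.

\begin{lemma}\label{lem:basic}
Let $X$ be a projective manifold of dimension $n$ with finite fundamental group and without rational curves.
\begin{itemize}
\item[(i)] If $D$ is effective, then $K_X+\delta D$ is semiample for all small rational $\delta\ge0$.
\item[(ii)] If $K_X\equiv0$, then pseudoeffective classes are nef, big classes are ample, and nef line bundles are semiample.
\item[(iii)] If $\alpha$ is nef with $\nu(\alpha)=n-1$, and $F$ is a general fiber of a fibration, then $\nu(\alpha|_F)\ge\dim F-1$.
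\end{itemize}
\end{lemma}

\begin{proof}
The pair $(X,\delta D)$ is klt, so $K_X+\delta D$ is nef by the Cone Theorem. Together with Theorem \ref{thm:ab}, this gives (i) and (ii). For (iii), the class $\alpha$ is big on a general hyperplane section $H$, hence on the subvarieties $F\cap H$, which cover $H$.
\end{proof}

Next, we exclude tori from the fibers by means of the following theorem.

\begin{theorem}[{\cite[Theorem 2.2]{BC24}}]\label{thm:BC}
Suppose that the Iitaka fibration of a projective manifold is a morphism, that its general fiber is an \'etale quotient of an abelian variety, and that no fiber contains a rational curve. Then a finite \'etale cover of the manifold is an abelian scheme over a finite cover of the base.
\end{theorem}

\begin{lemma}\label{lem:fibers}
Let $X$ be as in Lemma \ref{lem:basic}, and let $f\colon X\to B$ be a fibration whose general fiber $F$ satisfies $K_F\equiv0$. Then $\pi_1(F)$ is finite.
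\end{lemma}

\begin{proof}
We may assume that $X$ is simply connected. Suppose that $\pi_1(F)$ is infinite, so that $\dim B>0$. By \cite{Bea83} we have $F=(A\times Y)/G$, where $A$ is a non-zero abelian variety, $Y$ is simply connected, and $G$ acts freely and diagonally. The general fiber $T$ of $F\to Y/G$ is an \'etale quotient of $A$.

The map $F\to Y/G$ is intrinsic, since its fibers are the images of the orbits of $\operatorname{Aut}^0$ of any sufficiently large finite \'etale cover. By Galois descent from the geometric generic fiber, the varieties $T$ are therefore the general fibers of a proper morphism defined on a dense open subset of $X$.

Let $D$ be a general member of a movable linear system defining this rational map. By Lemma \ref{lem:basic}, the divisor $K_X+(K_X+\delta D)$ is a sum of two semiample divisors. It is numerically trivial on $T$ and has Iitaka dimension at least $n-\dim T$. So it defines a fibration $g\colon X\to Z$ with general fiber $T$, and $K_X$ is the pull-back of a nef $\Q$-divisor on $Z$. Replacing $g$ by $g\times g\colon X\times X\to Z\times Z$, we may assume that $\dim Z\ge2$.

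Let $M$ be very ample on $Z$. Let $X'\to X$ be the double cover branched along a general $R\in|2g^*M|$, which is smooth and irreducible. The manifold $X'$ has no rational curves, and its Iitaka fibration is the Stein factorization of $X'\to Z$. An abelian scheme has a section, so the fundamental group of its fiber injects in that of its total space. Hence $\pi_1(X')$ is infinite by Theorem \ref{thm:BC}.

On the other hand, $R$ cuts a smooth curve of positive self-intersection on a general complete intersection surface in $X$. By the Lefschetz theorem and \cite[Proposition 3.27]{Nor83}, the group $\pi_1(X\setminus R)$ is abelian. It is then finite, because $R$ is irreducible and non-zero in $H^2(X,\Q)$. But $\pi_1(X')$ is a quotient of a subgroup of it, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $X$ has no rational curves. Then $K_X$ is semiample. Let $F$ be a general fiber of the associated fibration, and let $m=\dim F$.

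If $\alpha^m\cdot F>0$, then $\alpha+K_X$ is big, and so $(\alpha+K_X)\cdot\alpha^{n-1}>0$. This is against our hypotheses. Therefore $m>0$, and $\nu(\alpha|_F)=m-1$ by Lemma \ref{lem:basic}(iii).

By Lemma \ref{lem:fibers}, the universal cover $\tilde F$ is a Calabi--Yau manifold without rational curves. The pull-back of $\alpha$ is a boundary point of its nef cone at which $V_{\tilde F}$ has multiplicity one. This contradicts Theorem \ref{thm:core}.
\end{proof}

\section{Proof of Theorem \ref{thm:core}}

Throughout this section $X$ is a simply connected Calabi--Yau manifold without rational curves. Projective $K3$ surfaces contain rational curves \cite{MM83}, so $n=\dim X\ge3$. For the same reason, Lemma \ref{lem:fibers} shows that
\begin{equation}\label{eq:three}
\text{the general fiber of a non-trivial fibration has dimension at least three.}
\end{equation}

The plan is to study an irrational boundary class $\alpha$ which is ample on the fibers of every fibration. Unless $V_X$ is a power of a quadratic form, approximating $\alpha$ by ample line bundles shows that $c_2(X)$ degenerates along $\alpha$. This forces $\Omega_X\langle\tau\alpha\rangle$ to be nef for large $\tau$. Finally, Ricci-flat metrics in classes tending to $\alpha$ produce a fibration on whose fibers $\alpha$ is not ample.

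\subsection{Fibrations and the second Chern class}

\begin{lemma}\label{lem:finite}
The manifold $X$ has only finitely many non-trivial fibrations.
\end{lemma}

\begin{proof}
Let $f$ be one of them, with general fiber $F$ of dimension $m$, and let $a$ be the pull-back of an ample class. By the Hodge index theorem, the classes which are numerically trivial on $F$ form the rational subspace
$$
N=\{u\in N^1(X)_\R\mid u\cdot a^{n-m}\cdot\beta^{m-1}=0\text{ for all }\beta\}.
$$
Since $H^1(F,\OO_F)=0$, a divisor $D$ with class in $N$ is $\Q$-linearly equivalent to a vertical one. So $ca\pm D$ are effective, hence nef, for $c\gg0$.

This has two consequences. First, $N$ is orthogonal exactly to the curves contracted by $f$, so it determines $f$. Second, $N\otimes\mathbb C$ lies in the algebraic set
$$
\Sigma_m=\{u\in N^1(X)_{\mathbb C}\mid u^{n-m+1}\cdot\beta^{m-1}=0\text{ for all }\beta\}.
$$
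Differentiating these equations, we see that the Zariski tangent space of $\Sigma_m$ at $a$ is contained in $N\otimes\mathbb C$. Thus $N\otimes\mathbb C$ is one of the finitely many irreducible components of $\Sigma_m$.
\end{proof}

The next estimate is a count of valuation vectors, as in \cite{LM09}; compare also \cite{AI20}. We denote Seshadri constants by $\varepsilon(L;x)$.

\begin{lemma}\label{lem:count}
For every ample line bundle $L$ and every $x\in X$, we have
$$
h^0(X,L)\le\Bigl(1+\frac n{\varepsilon(L;x)}\Bigr)^n\frac{L^n}{n!}.
$$
\end{lemma}

\begin{proof}
Fix coordinates and a trivialization at $x$. Let $\Gamma_m\subset\mathbb N^n$ be the set of exponents of the lowest monomials of the non-zero sections of $mL$, for the graded lexicographic order. Then $\#\Gamma_m=h^0(mL)$ and $\Gamma_m+\Gamma_b\subset\Gamma_{m+b}$.

Take $0<e<\varepsilon(L;x)$ and $b=\lceil nm/e\rceil$. For $m\gg0$ the bundle $bL$ separates $nm$-jets at $x$ \cite[Theorem 5.1.17]{Laz04}, so $\Gamma_b$ contains the cube $\{0,\dots,m-1\}^n$. The translates of this cube by the vectors $mv$, $v\in\Gamma_1$, are disjoint. Hence $m^nh^0(L)\le h^0((m+b)L)$. Now let $m\to\infty$, and then $e\to\varepsilon(L;x)$.
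\end{proof}

We now fix a very general point $x\in X$, in the following sense. The subvarieties of $X$ form countably many irreducible families, which we take injectively parametrized and with a simultaneous resolution. The maps to $X$ from pointed smooth projective curves form countably many families with smooth base. We ask that $x$ be general with respect to each of these families. In particular, it lies on no member of a non-covering family, and it is a regular value of each evaluation map at the marked point. We also ask that $\varepsilon(L;x)$ be maximal for every ample $L$.

\begin{lemma}\label{lem:residue}
Let $\Delta$ be an effective $\Q$-divisor whose non-klt locus $\Nklt(X,\Delta)$ contains $x$. Then $\Nklt(X,\Delta)$ contains every irreducible curve $C\ni x$ with $\Delta\cdot C<1$.
\end{lemma}

\begin{proof}
Let $y\in C^\nu$ lie over $x$. The curve $C^\nu$ is a fiber of a smooth family $\mathcal C\to T$ over a smooth base, with a section $\sigma$ through $y$ and a map $g\colon\mathcal C\to X$ which is smooth at $y$.

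If the claim fails, the zero scheme of the multiplier ideal $\mathcal J=\mathcal J(g^*\Delta)$ contains $y$ but not $C^\nu$. Shrink $T$ so that it is affine and this scheme is finite over it. As $\sigma-g^*\Delta$ is relatively ample, Nadel vanishing gives $H^1(\mathcal C,\omega_{\mathcal C}(\sigma)\otimes\mathcal J)=0$. So some section of $\omega_{\mathcal C}(\sigma)$ does not vanish at $y$. Its restriction to $C^\nu$ is a meromorphic $1$-form with exactly one pole, which is simple. This violates the residue theorem.
\end{proof}

We recall three standard facts, for an ample line bundle $L$.

\begin{itemize}
\item[(A)] (\cite[Theorems 1 and 3.1]{EKL95}) We have $\varepsilon(L;x)\ge1/n$. If $\varepsilon(L;x)<e$, then $x$ lies on a subvariety $Z$ of some dimension $d>0$ with $L^d\cdot Z<(de)^d$.

\item[(B)] (\cite{AS95}, \cite[\S10.4]{Laz04}) Say that a subvariety $Z\ni x$ \emph{has cost} $\delta$ if there is an effective $\Q$-divisor $\Delta\equiv\delta L$, log canonical at $x$, with $\Nklt(X,\Delta)=Z$ near $x$. By convention $X$ has cost zero. If $Z$ has cost $\delta$ and dimension $d>0$, then some $Z'\subsetneq Z$ has cost at most $\delta+2d/(L^d\cdot Z)^{1/d}$. Moreover $m_0L=K_X+m_0L$ is globally generated, for some $m_0$ depending only on $n$.

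\item[(C)] (Subadjunction, \cite{Kaw98}, \cite[8.6.1 and 8.7.1]{Kol07}) Let $\Delta$ be an effective $\Q$-divisor on a projective manifold $Y$. Let $Z$ be a $d$-dimensional component of $\Nklt(Y,\Delta)$, $d>0$, at whose generic point the pair is log canonical. Then, for all nef classes $\beta_i$ on $Y$,
$$
K_{Z^\nu}\cdot\beta_1\cdots\beta_{d-1}\le(K_Y+\Delta)\cdot\beta_1\cdots\beta_{d-1}\cdot Z.
$$
\end{itemize}

\begin{proposition}\label{prop:c2}
The ratio $c_2(X)\cdot L^{n-2}/L^n$ is bounded on the set of ample line bundles. It tends to zero along any sequence $L_j$ such that $L_j^n\to\infty$ and $L_j^{\dim F}\cdot F\to\infty$ for the general fiber $F$ of every non-trivial fibration.
\end{proposition}

\begin{proof}
By Kodaira vanishing and Lemma \ref{lem:count}, for all $m\ge1$ we have
$$
0\le\frac{n!\,\chi(mL)}{L^n}=m^n+\frac{n(n-1)}{12}\,\frac{c_2(X)\cdot L^{n-2}}{L^n}\,m^{n-2}+\cdots\le\Bigl(m+\frac n{\varepsilon(L;x)}\Bigr)^n.
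$$
By (A) and interpolation, these polynomials in $m$ have bounded coefficients. If $\varepsilon(L_j;x)\to\infty$, any limit polynomial is at most $m^n$ for all $m\ge1$. Its coefficient of $m^{n-2}$, being non-negative, is then zero. So it is enough to reach a contradiction assuming, after passing to a subsequence, that $\varepsilon(L_j;x)$ is bounded.

Let $d$ be the least integer such that, along some further subsequence, there are $d$-dimensional subvarieties $Z_j\ni x$ of cost $\delta_j\to0$ with respect to $L_j$. By (B) we have $d<n$, and the numbers $L_j^d\cdot Z_j$ are bounded.

We claim that, given $M$, for $j\gg0$ the variety $Z_j$ contains every subvariety $W\ni x$ of dimension $w>0$ with $L_j^w\cdot W\le M$. Indeed, $|m_0L_j|$ gives a finite map $W\to\PP^w$. The preimage of a line through the image of $x$ has a component $C\ni x$ which is a curve with $L_j\cdot C\le m_0^nM$, and these curves are dense in $W$. They lie in $Z_j$ by Lemma \ref{lem:residue}, as soon as $\delta_jm_0^nM<1$.

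The claim and (A) give $d>0$. The claim also shows that, for $j\gg0$, $Z_j$ is the only member of its family which passes through $x$. Compactifying and resolving this family, we get a birational morphism $g\colon Y\to X$ and a fibration $p\colon Y\to T$ of projective manifolds. The general fiber $\tilde Z$ of $p$ resolves a general member $Z$ of the family.

The class $K_Y$ is represented by an effective divisor $E$ whose support contains all $g$-exceptional divisors. By (C), for $j\gg0$,
$$
0\le E\cdot g^*L_j^{d-1}\cdot\tilde Z=K_{Z_j^\nu}\cdot L_j^{d-1}\le\delta_j\,L_j^d\cdot Z_j<1.
$$
So this integer is zero. Let $A$ be a very ample divisor on $T$ and put $D=g_*p^*A$. Then $g^*D-p^*A$ is exceptional, whence $D\cdot L_j^{d-1}\cdot Z=0$. The divisor $D$ is semiample by Lemma \ref{lem:basic}, and its Iitaka dimension is at least $\dim T=n-d$. Thus $Z$ is a general fiber of the fibration defined by $D$. By Lemma \ref{lem:finite}, the boundedness of $L_j^d\cdot Z_j$ contradicts our hypothesis.
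\end{proof}

\subsection{Positivity of the twisted cotangent bundle}

The following is a numerical version of Kawamata's equidimensionality theorem \cite{Kaw91}. The second half of the proof follows Takayama's argument in \cite{Tak08}.

\begin{proposition}\label{prop:equi}
Let $\alpha$ be a nef class with $\nu(\alpha)=n-k$, $0<k<n$. Every ample divisor has a very ample multiple $A$ such that $\alpha$ is ample on the intersection of $k$ very general members of $|A|$.
\end{proposition}

\begin{proof}
Call a subvariety $Z$ \emph{null} if $\dim Z>0$ and $\alpha^{\dim Z}\cdot Z=0$. On an intersection $Y$ as in the statement, $\alpha$ is nef and big. By \cite[\S5]{ELMNP09}, the union of the null subvarieties of $Y$ is the augmented base locus $\mathbf B_+(\alpha|_Y)$, and its components are null. Let $d(A)$ be its dimension for very general $Y$, with $d(A)=0$ if it is empty. Choose the multiple $A$ so that $d=d(A)$ is minimal, and suppose that $d>0$. Put $H=nA$ and $d'=d(H)\ge d$.

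The relative Chow variety of $d'$-cycles over $|H|^k$ has countably many projective components, and each component of a limit of null cycles is null. So there is an irreducible closed set $I\subset X\times|H|^k$ with the following properties. Its general fiber over $|H|^k$ contains a null subvariety of dimension $d'$. For every $(z,H_1,\dots,H_k)\in I$, such a subvariety passes through $z$ and lies in $\bigcap H_i$.

Let $W$ be the image of $I$ in $X$, so that $\dim W\ge d'+k$. For $z\in W$, the fiber $I_z\subset|H|^k$ has codimension at most $n-d'\le n-1$. It therefore meets every product of $k$ linear subspaces of dimension $n-1$.

Take a very general $Y'=\{h_1=\dots=h_k=0\}$ with $h_i\in H^0(A)$, a point $z\in W\cap Y'$, and $s\in H^0(A)$ with $s(z)\ne0$. Consider the linear systems
$$
\langle h_is^{n-1},h_i^2s^{n-2},\dots,h_i^n\rangle\subset|H|,\qquad i=1,\dots,k.
$$
Near $z$, every member of the $i$-th system has support $\{h_i=0\}$. Since their product meets $I_z$, a null subvariety of dimension $d'$ passes through $z$ and lies in $Y'$. Hence $W\cap Y'\subset\mathbf B_+(\alpha|_{Y'})$, which forces $d'=d$ and $\dim W=d+k$. Consequently, if $Y$ is cut out by $k$ very general members of $|H|$, then $Z=W\cap Y$ is a component of $\mathbf B_+(\alpha|_Y)$.

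Choose a small ample class $a$ on $Y$ such that $\alpha|_Y-a$ is a $\Q$-divisor with stable base locus $\mathbf B_+(\alpha|_Y)$. Add up many general members of a large multiple of it, and rescale by the log canonical threshold at the generic point of $Z$. We obtain $\Delta\equiv c(\alpha|_Y-a)$, $c>0$, such that (C) applies to $Z$.

By adjunction, $K_Y=kH|_Y$ and $K_{Z^\nu}=(K_{W^\nu}+kH)|_{Z^\nu}$. With $e=\nu(\alpha|_Z)\le d-1$, we thus get from (C)
$$
K_{W^\nu}\cdot\alpha^e\cdot H^{d+k-1-e}\le c(\alpha-a)\cdot\alpha^e\cdot H^{d-1-e}\cdot Z=-c\,a\cdot\alpha^e\cdot H^{d-1-e}\cdot Z<0.
$$
So the canonical class of a resolution of $W$ is not pseudoeffective. Then $W$ is uniruled by \cite{BDPP13}, which is impossible.
\end{proof}

\begin{proposition}\label{prop:nef}
Let $H$ be an ample divisor, and let $\alpha$ be a nef class such that the line $\alpha+\R H$ contains a rational point. Suppose that $\nu(\alpha)=n-k\ge2$, with $k>0$, and that
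$$
c_2(X)\cdot\alpha^{n-k-1}\cdot H^{k-1}=0.
$$
Then $\Omega_X\langle\tau\alpha\rangle$ is nef for $\tau\gg0$.
\end{proposition}

\begin{proof}
Replace $H$ by the multiple given by Proposition \ref{prop:equi}. Let $X=Y_0\supset Y_1\supset\dots\supset Y_k$ be cut out by very general members of $|H|$. Let $L=\alpha+\epsilon H$ be rational, with $\epsilon\to0^+$. By Miyaoka's inequality, the hypothesis gives $c_2(X)\cdot\alpha^{n-2-b}\cdot H^b=0$ for all $b<k$. Therefore, for $0\le j\le k$,
\begin{equation}\label{eq:orders}
H^j\cdot L^{n-j}\asymp\epsilon^{k-j},\qquad c_2(X)\cdot H^j\cdot L^{n-2-j}=O(\epsilon^{k-j}).
\end{equation}

Fix $j<k$. For $i\le j$, let $\sigma_i$ be $\mu_{\max}-\mu_{\min}$ for $\Omega_X|_{Y_i}$, with respect to $H^{j-i}\cdot L^{n-1-j}$. We have $\sigma_0=0$. For $i<j$, Langer's restriction inequality \cite[Theorem 3.1]{Lan04} gives
$$
\sigma_{i+1}^2\le2n\,(H^{j+1}\cdot L^{n-1-j})\,(c_2(X)\cdot H^{j-1}\cdot L^{n-1-j})+n^2\sigma_i^2.
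$$
By \eqref{eq:orders} it follows that $\sigma_j=O(\epsilon^{k-j})=O(L^{n-j}\cdot Y_j)$.

Since $\alpha|_{Y_k}$ is ample, $\Omega_X\langle\tau\alpha\rangle$ and $T_X\langle\tau\alpha\rangle$ are nef on $Y_k$ for a large integer $\tau$. The estimates above are exactly what is needed to apply Proposition \ref{prop:app} of the Appendix to $\tau\alpha$, successively on $Y_{k-1},\dots,Y_0$.
\end{proof}

\subsection{Degenerating Ricci-flat metrics}

We come to the analytic part of the proof. The idea of extracting a subsheaf from degenerating metrics is that of Uhlenbeck and Yau \cite{UY86}. We have no pointwise curvature bound for the Ricci-flat metrics, so we first replace them by metrics whose curvature is bounded on one side.

\begin{proposition}\label{prop:metric}
Let $\alpha\ne0$ be a nef class such that $\alpha^n=0$ and $\Omega_X\langle\alpha\rangle$ is nef. Then either $X$ is a non-trivial product, or there are a pseudoeffective divisor $M\not\equiv0$ and a constant $c>0$ such that $c\alpha-M$ is pseudoeffective.
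\end{proposition}

\begin{proof}
Put $dd^c=\frac i{2\pi}\partial\bar\partial$. Fix an ample class $H$ and let $L=\alpha+\epsilon H$, $0<\epsilon\le1$. Let $\omega_0\in H$ and $\omega\in L$ be the Ricci-flat K\"ahler forms \cite{Yau78}, and let $h_0$ and $h$ be the corresponding metrics on $T_X$. They define the same probability measure $\mu$, and $\det h=v_\epsilon\det h_0$, where $v_\epsilon=L^n/H^n\to0$. Write
$$
\omega=\alpha_0+\epsilon\omega_0+dd^c\phi,\qquad\sup\phi=0,
$$
with $\alpha_0$ a fixed smooth form in $\alpha$. All constants below are independent of $\epsilon$.

\smallskip
\emph{Step 1: an envelope with large contact set.} On the bundle $\PP=\PP(\Omega_X)$ of tangent lines, $h$ gives a representative $\omega_{FS}+\kappa$ of $\xi$. Here $\omega_{FS}$ is the vertical Fubini--Study form and $\kappa$ is the horizontal curvature term. Since $\omega$ is Ricci-flat, $\operatorname{tr}_\omega\kappa=0$. For $\tau>1$ the class of $\theta=\omega_{FS}+\kappa+\tau\omega$ is K\"ahler. Let
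$$
u=\sup\{\varphi\le0\mid\varphi\text{ is $\theta$-psh}\},\qquad\Gamma=\{u=0\}.
$$
By \cite{Ber19,Tos18}, $u$ is $C^{1,1}$, we have $\theta\ge0$ almost everywhere on $\Gamma$, and $\int_\Gamma\theta^{2n-1}=(\xi+\tau L)^{2n-1}$. Where $\theta\ge0$, the inequality between arithmetic and geometric means gives $(\kappa+\tau\omega)^n\le\tau^n\omega^n$. Using also that $\xi+L$ is nef, we obtain
$$
\binom{2n-1}n(\tau-1)^nL^n\le(\xi+\tau L)^{2n-1}\le\binom{2n-1}n\tau^n\int_\Gamma\omega^n\wedge\omega_{FS}^{n-1}.
$$
So $\Gamma$ has mass at least $(1-1/\tau)^n$ for the probability measure $\mu\wedge\omega_{FS}^{n-1}$.

There is a $\delta>0$ with the following property: an $\omega_{FS}$-psh function $\varphi\le0$ on $\PP^{n-1}$ which vanishes on a set of mass at least $1-\delta$ satisfies $\int e^{-(n+1)\varphi}\omega_{FS}^{n-1}\le2$. Otherwise a sequence of counterexamples would tend to $0$ in $L^1$, and the integrals would tend to $1$ by \cite[Theorem 0.2]{DK01}. Fix $\tau$ with $(1-1/\tau)^n\ge1-\delta/2$. Then
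\begin{equation}\label{eq:good}
\int_{\PP_z}e^{-(n+1)u}\omega_{FS}^{n-1}\le2
\end{equation}
for all $z$ in a set $G_\epsilon\subset X$ with $\mu(G_\epsilon)\ge1/2$.

\smallskip
\emph{Step 2: a comparison metric.} Define a continuous Hermitian metric on $\Omega_X$ by
$$
\|\eta\|^2=n\int_{\PP_z}\frac{|\eta(v)|^2}{|v|_h^2}\,e^{-(n+1)u}\,\omega_{FS}^{n-1},\qquad\eta\in\Omega_{X,z},
$$
and let $g$ be the dual metric on $T_X$. For $u=0$ the formula would give back $h$. So $u\le0$ and \eqref{eq:good} yield
\begin{equation}\label{eq:gh}
g\le h\ \text{ on }X,\qquad g\ge h/(2n)\ \text{ on }G_\epsilon.
\end{equation}
The holomorphic volume form has constant $h$-norm. Hence, up to a constant factor, $\|\cdot\|$ is the $L^2$ metric on the direct image $\Omega_X\otimes K_X\simeq\Omega_X$ of $K_{\PP/X}\otimes\OO(n+1)$. The metric used on $\OO(n+1)$ has curvature at least $-b\omega$, where $b=(n+1)\tau$.

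Twist by a local potential of $b\omega$ and apply the positivity of direct images \cite{Bern09,PT18}. We find that $dd^c\log|v|_g^2\ge-b\omega$ on the total space of $T_X$. Now set
$$
\tilde g=e^{b\phi-a}g,
$$
where $a=a_\epsilon$ is the least constant for which $\tilde g\le h_0$. Griffiths negativity passes to exterior powers. So, on the total space of $\Lambda^rT_X$,
\begin{equation}\label{eq:psh}
dd^c\log|w|^2_{\tilde g}\ge-rb(\alpha_0+\epsilon\omega_0).
\end{equation}

The functions $\psi_r=\log(|w|^2_{\tilde g}/|w|^2_{h_0})\le0$ on $\PP(\Omega_X^r)$ are thus uniformly quasi-psh. Along a suitable sequence $\epsilon\to0$, each of them either tends to $-\infty$ uniformly, or converges in $L^1$ and almost everywhere to a quasi-psh function. As $\sup\psi_1=0$, there is a largest $r\ge1$ for which the second alternative holds. Let $\psi$ be the limit of $\psi_r$.

\smallskip
\emph{Step 3: the case $r=n$.} Here $\psi_n$ is a function on $X$, and
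$$
\det h/\det g=v_\epsilon\,e^{n(b\phi-a)-\psi_n}.
$$
The potentials $\phi$ are bounded in $L^1(\mu)$, so $\phi\ge-C$ at some point of $G_\epsilon$. Evaluating there, and using \eqref{eq:gh} and $\psi_n\le0$, we get $v_\epsilon e^{-na}\le C$. Since $g\le h$, on all of $X$ we then have
$$
h\le\frac{\det h}{\det g}\,g\le v_\epsilon\,e^{(n-1)(b\phi-a)-\psi_n}h_0\le Cv_\epsilon^{1/n}e^{-\psi_n}h_0.
$$
Let $Z$ be the proper analytic subset where $e^{-2\psi}$ is not locally integrable. By \cite[Theorem 0.2]{DK01}, the functions $e^{-\psi_n}$ are bounded in $L^1_{\rm loc}(X\setminus Z)$. Hence any weak limit of the forms $\omega$ is a closed positive current in $\alpha$ supported on $Z$. It is a non-zero effective $\R$-divisor, and we take for $M$ one of its components.

\smallskip
\emph{Step 4: the case $r<n$.} For almost every $z$, the function $\psi$ is not identically $-\infty$ on the fiber over $z$, and $\psi_r\to\psi$ almost everywhere on that fiber. Since $\psi_{r+1}\to-\infty$, any cluster value of the bounded forms $\tilde g_z$ then has rank exactly $r$. Its $r$-th exterior power is $|\lambda_z|^2$, for a non-zero decomposable $\lambda_z\in\Omega^r_{X,z}$. So, by \eqref{eq:psh}, $\psi$ defines a closed positive current $S$ on $\PP(\Omega^r_X)$ in the class $\xi+rb\alpha$, whose restriction to almost every fiber is the hyperplane $\{\lambda_z=0\}$.

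Let $S=\sum c_i[D_i]+R$ be its Siu decomposition. The restriction of $R$ to almost every fiber is $c'[\lambda_z=0]$, with a constant $c'\ge0$. Suppose that $c'>0$. By Fubini's theorem, the zero set of the multiplier ideal of $R/c'$ then contains almost all these hyperplanes. But by Skoda's theorem this zero set has codimension at least two. So $c'=0$.

It follows that $S\ge[D]$ for a prime divisor $D$ which restricts to $\{\lambda_z=0\}$ on almost every fiber. This $D$ is defined by a pointwise decomposable section
$$
\lambda\in H^0(X,\Omega^r_X\otimes\OO_X(M))
$$
for some divisor $M$. The current $S-[D]$ shows that $rb\alpha-M$ is pseudoeffective.

The section $\lambda$ is a non-zero map $\Omega_X^{n-r}\simeq\Lambda^rT_X\to\OO_X(M)$. On a manifold with pseudoeffective canonical class, torsion-free quotients of tensor powers of $\Omega_X$ have pseudoeffective determinant \cite{CP19}. Hence $M$ is pseudoeffective.

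Finally, if $M\equiv0$, then $M$ is trivial and $\lambda$ is a holomorphic form. It is parallel by Bochner's principle, so its kernel is a parallel subbundle of rank $n-r$. In this case $X$ is a non-trivial product by the de Rham decomposition theorem.
\end{proof}

\subsection{Conclusion}

We prove Theorem \ref{thm:core} by induction on $n$. It is clear if $\rho(X)=1$, so let $\rho(X)\ge2$.

The boundary of the nef cone is a topological hypersurface. By Lemma \ref{lem:basic}(ii) it is contained in $\{V_X=0\}$. So a dense open part of it lies in the smooth locus of the corresponding reduced hypersurface. Let $U\not\ni0$ be a connected open cone in this part. Let $P$ be the $\Q$-irreducible factor of $V_X$ vanishing on $U$, and $k$ its multiplicity. Then $\nu(\alpha)=n-k$ for all $\alpha\in U$.

If $P$ is linear, a rational point of $U$ defines a fibration with $k$-dimensional general fiber, and $k\ge3$ by \eqref{eq:three}. Assume from now on that $\deg P\ge2$, so that $2k\le n$. We must show that $k\ge2$ and that $P$ is quadratic of rank at most four. By Lemma \ref{lem:finite}, after shrinking $U$ we are in one of two cases.
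\begin{itemize}
\item[(I)] For some non-trivial fibration, with general fiber $F$, we have $\alpha^{\dim F}\cdot F=0$ for all $\alpha\in U$.
\item[(II)] For every non-trivial fibration, we have $\alpha^{\dim F}\cdot F>0$ for all $\alpha\in U$.
\end{itemize}

In case (I), the induction hypothesis applies to the universal cover $\tilde F$, by Lemma \ref{lem:fibers}. The pull-back map sends $U$ to the boundary of the nef cone of $\tilde F$. So $P$ divides the pull-back of one of the forms $\ell_i,q_j$ of $\tilde F$. This pull-back is non-zero, since it does not vanish on ample classes. Hence $P$ is quadratic of rank at most four. Moreover $\nu(\alpha|_F)\le\dim F-2$ by induction, so $k\ge2$ by Lemma \ref{lem:basic}(iii).

In case (II), every $\alpha\in U$ has the following property:
\begin{equation}\label{eq:star}
\text{if $M$ is a divisor and $M$, $c\alpha-M$ are pseudoeffective, then $M\equiv0$.}
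\end{equation}
Indeed, otherwise $M$ is semiample and not big, so it defines a non-trivial fibration. By (II) the class $\alpha+M$ is then big, and so is $\alpha$, which is absurd.

In particular $U$ contains no rational point. Furthermore $X$ is not a non-trivial product, because $\alpha$ would be a sum of classes from the two factors, and one of these would not be big.

Suppose that $2k=n$. Then $P$ is an indefinite quadratic form, $V_X$ is proportional to $P^k$, and $k\ge2$. If $P$ had rank at least five, it would have a smooth rational zero by Meyer's theorem, and rational points would be dense in $U$. So its rank is at most four. This rank equals $\rho(X)$, since the nef cone contains no line. A manifold without non-trivial fibrations always falls under case (II). Thus both assertions of the theorem follow once we exclude the possibility $2k<n$.

Assume then that $2k<n$, and fix an ample divisor $H$. Project a rational class close to $U$ onto the boundary along $H$, and rescale. We find $\alpha=D-\vartheta H\in U$, with $D$ a divisor and $\vartheta$ irrational. Continued fractions give infinitely many pairs of integers $p,q$ with $q>0$ and $0<\epsilon:=q\vartheta-p<1/q$. The divisors
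$$
L=qD-pH=q\alpha+\epsilon H
$$
are ample, and $L^n\asymp q^{n-k}\epsilon^k$.

Suppose that $c_2(X)\cdot\alpha^{n-k-1}\cdot H^{k-1}>0$. All the terms in the expansion of $c_2(X)\cdot L^{n-2}$ are non-negative, so for some $c>0$
$$
\frac{c_2(X)\cdot L^{n-2}}{L^n}\ge\frac c{q\epsilon}\ge c.
$$
By the first part of Proposition \ref{prop:c2}, $q\epsilon$ stays away from zero. Hence $L^n\asymp q^{n-2k}\to\infty$. By (II) we also have $L^{\dim F}\cdot F\to\infty$ for every non-trivial fibration. This contradicts the second part of Proposition \ref{prop:c2}.

Therefore $c_2(X)\cdot\alpha^{n-k-1}\cdot H^{k-1}=0$. By Proposition \ref{prop:nef}, $\Omega_X\langle\tau\alpha\rangle$ is nef for large $\tau$. Since $X$ is not a product, Proposition \ref{prop:metric} applied to $\tau\alpha$ contradicts \eqref{eq:star}. \qed

\section{Proof of Theorem \ref{thm:applic} and of the corollaries}

In each proof we pass to the universal cover, and we assume that $X$ has no rational curves. In particular $n\ge3$.

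\begin{proof}[Proof of Theorem \ref{thm:applic}]
Let $A$ be the pull-back of an ample divisor on the base, and let $H$ be ample. Let $t_0$ be the largest real number such that $\alpha=H-t_0A$ is nef. By Theorem \ref{thm:core}, $t_0$ is a multiple root of $V_X(H-tA)\in\Q[t]$. This polynomial has degree at most two. So $t_0$ is rational and $\nu(\alpha)=n-2$. Then $\alpha$ defines a fibration in surfaces, against \eqref{eq:three}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rho}]
The kernels of the forms $\ell_i$ and $q_j$ of Theorem \ref{thm:core} meet in a subspace of codimension at most $s+4t\le3s+4t\le n$. If $\rho(X)>n$, this subspace contains a class $u\ne0$. For $H$ ample, the line $H+\R u$ then never meets the boundary of the nef cone. But the nef cone contains no line.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:five}]
By \eqref{eq:three} and Theorem \ref{thm:applic}, both the general fiber and the base of a non-trivial fibration have dimension at least three. So there is no such fibration if $n\le5$. The first assertion now follows from Lemma \ref{lem:basic}(ii). The second follows from the last sentence of Theorem \ref{thm:core}, because a quintic form is not a power of a quadratic one.
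\end{proof}

\section{Appendix: Extending nefness from an ample divisor}

We prove here the criterion used in Proposition \ref{prop:nef}. It is a quantitative form of the Enriques--Severi--Zariski lemma, in the spirit of the boundedness arguments for semistable sheaves (see \cite{Lan04}).

For a $\Q$-divisor $D$ on a projective variety of dimension $e$, let $\widehat h^i(D)=\limsup e!\,h^i(mD)/m^e$, taken over sufficiently divisible $m$. We use the theorem of \cite{dFKL07}: if $A$ is ample and $\widehat h^i(D-tA)=0$ for all $i>0$ and all small rational $t\ge0$, then $D$ is ample.

\begin{proposition}\label{prop:app}
Let $Y$ be a projective manifold of dimension $d\ge3$, let $H\subset Y$ be a smooth ample divisor, and let $E$ be a vector bundle of rank $r$ with $c_1(E)=0$. Let $\alpha$ be a nef class such that $L=\alpha+\epsilon H$ is rational for a sequence $\epsilon\to0^+$. Assume that:
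\begin{itemize}
\item[(i)] $\alpha^d=c_2(E)\cdot\alpha^{d-2}=0$;
\item[(ii)] the Harder--Narasimhan slopes of $E$ with respect to $L^{d-1}$ are $O(L^d)$;
\item[(iii)] $E\langle\alpha\rangle$ and $E^*\langle\alpha\rangle$ are nef on $H$.
\end{itemize}
Then $E\langle\alpha\rangle$ and $E^*\langle\alpha\rangle$ are nef on $Y$.
\end{proposition}

\begin{proof}
By symmetry it suffices to treat $E$. Fix $L$, and let $A=qL$ be a sufficiently divisible very ample multiple. Cut out $Y=Z_d\supset\dots\supset Z_2=S\supset Z_1=C$ by general members of $|A|$. By the Mehta--Ramanathan theorem, the Harder--Narasimhan filtration of $E$ restricts to that of $E|_C$.

Take $N\gg0$, depending on these choices, and put
$$
m=qN,\qquad G=\operatorname{Sym}^mE,\qquad G(j)=G\otimes\OO_Y(jA).
$$
The cohomology of $G(N)$ is that of $m(\xi+L)$ on $\PP(E)$. Below, $c$ denotes constants independent of $\epsilon$, $q$ and $N$.

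By (iii), $E\langle L\rangle$ is ample on $H$. Fujita's vanishing theorem on $\PP(E|_H)$ gives
\begin{equation}\label{eq:fuj}
H^i(H,G(j)\otimes\OO_H(lH))=0\qquad\text{for }i>0,\ j\ge N,\ l\ge0.
\end{equation}
By descending induction on $l$, it follows that $H^i(Y,G(j)\otimes\OO_Y(lH))=0$ for $i\ge2$ in the same range. The same argument applies to $G^*\otimes K_Y$. So, by Serre duality, $H^i(Y,G(-j))=0$ for $i\le d-2$ and $j\ge N$.

Restricting step by step, we get $H^i(Z_s,G(-j))=0$ for $i\le s-2$ and $j\ge N$. In particular $H^1(Z_s,G(-N))=0$ for $s\ge3$. Summing the inequalities
$$
h^1(Z_s,G(j))\le h^1(Z_s,G(j-1))+h^1(Z_{s-1},G(j)),
$$
we arrive at
\begin{equation}\label{eq:esz}
h^1(Y,G(N))\le(2N)^{d-2}\max_{|j|\le N}h^1(S,G(j)).
\end{equation}

We now bound the right-hand side. By (ii), the Harder--Narasimhan slopes of $G|_C$ have absolute value at most $cNA^d$. Thus $h^0(C,G(i))$ vanishes for $i<-cN$, and it is at most $cNA^d\rk G$ for $i\le N$. Dually, $h^1(C,G(i))$ vanishes for $i>cN$, and it is at most $cNA^d\rk G$ for $i\ge-N$. So, for $|j|\le N$,
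$$
h^0(S,G(j))+h^2(S,G(j))\le\sum_{i\le j}h^0(C,G(i))+\sum_{i>j}h^1(C,G(i))\le cN^2A^d\rk G.
$$
On the other hand, Riemann--Roch gives
$$
\frac{\chi(S,G(j))}{\rk G}=\frac{j^2}2A^d-\frac{m^2}{r(r+1)}\,c_2(E)\cdot A^{d-2}+O(N).
$$
Insert these two estimates in \eqref{eq:esz} and let $N\to\infty$. We obtain
$$
\widehat h^1(\xi+L)\le c\bigl(L^d+|c_2(E)\cdot L^{d-2}|\bigr).
$$
By (i), the right-hand side tends to zero with $\epsilon$.

By \eqref{eq:fuj}, the number $h^1(Y,G(N)\otimes\OO_Y(lH))$ does not increase with $l\ge0$, and we saw that the higher groups vanish. Letting $\epsilon\to0$, we conclude that $\widehat h^i(\xi+\alpha+sH)=0$ for all $i>0$, whenever $s>0$ and this class is rational. The hypotheses persist when $\alpha$ is replaced by $\tau\alpha$ with $\tau\ge1$ rational, so the same holds for $\xi+\tau\alpha+sH$.

Finally, choose an integer $l$ such that $\xi+lH$ is ample. For small rational $t\ge0$, the class $(\xi+\alpha+sH)-t(\xi+lH)$ is a positive multiple of one of the classes just considered. By \cite{dFKL07}, the class $\xi+\alpha+sH$ is ample. It remains to let $s\to0$.
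\end{proof}

\begin{thebibliography}{ELMNP09}

\bibitem[AI20]{AI20} F. Ambro, A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem[Ane18]{Ane18} F. Anella, \emph{Rational curves on genus one fibrations}, arXiv:1809.09485.

\bibitem[AS95]{AS95} U. Angehrn, Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995).

\bibitem[BC24]{BC24} K. Broder, F. Campana, \emph{Weakly special manifolds with no rational curves}, arXiv:2410.06402.

\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[Bea83]{Bea83} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem[Ber19]{Ber19} R. Berman, \emph{From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).

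\bibitem[Bern09]{Bern09} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).

\bibitem[CP19]{CP19} F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem[DF14]{DF14} S. Diverio, A. Ferretti, \emph{On a conjecture of Oguiso about rational curves on Calabi--Yau threefolds}, Comment. Math. Helv. 89 (2014).

\bibitem[dFKL07]{dFKL07} T. de Fernex, A. K\"uronya, R. Lazarsfeld, \emph{Higher cohomology of divisors on a projective variety}, Math. Ann. 337 (2007).

\bibitem[DFM16]{DFM16} S. Diverio, C. Fontanari, D. Martinelli, \emph{Rational curves on fibered Calabi--Yau manifolds}, arXiv:1607.01561.

\bibitem[DK01]{DK01} J.-P. Demailly, J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

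\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[ELMNP09]{ELMNP09} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye, M. Popa, \emph{Restricted volumes and base loci of linear series}, Amer. J. Math. 131 (2009).

\bibitem[HBW92]{HBW92} D. R. Heath-Brown, P. M. H. Wilson, \emph{Calabi--Yau threefolds with $\rho>13$}, Math. Ann. 294 (1992).

\bibitem[Kaw91]{Kaw91} Y. Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. 105 (1991).

\bibitem[Kaw98]{Kaw98} Y. Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J. Math. 120 (1998).

\bibitem[Kol07]{Kol07} J. Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, in: Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007.

\bibitem[Kol15]{Kol15} J. Koll\'ar, \emph{Deformations of elliptic Calabi--Yau manifolds}, in: Recent advances in algebraic geometry, Cambridge Univ. Press, 2015.

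\bibitem[Lan04]{Lan04} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LM09]{LM09} R. Lazarsfeld, M. Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ecole Norm. Sup. 42 (2009).

\bibitem[LP18]{LP18} V. Lazi\'c, T. Peternell, \emph{Maps from K-trivial varieties and connectedness problems}, arXiv:1808.01115.

\bibitem[LS22]{LS22} H. Liu, R. Svaldi, \emph{Rational curves and strictly nef divisors on Calabi--Yau threefolds}, Doc. Math. 27 (2022).

\bibitem[Miy87]{Miy87} Y. Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, in: Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. 10, 1987.

\bibitem[MM83]{MM83} S. Mori, S. Mukai, \emph{The uniruledness of the moduli space of curves of genus 11}, in: Lecture Notes in Math. 1016, Springer, 1983.

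\bibitem[Nor83]{Nor83} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[Ogu93]{Ogu93} K. Oguiso, \emph{On algebraic fiber space structures on a Calabi--Yau 3-fold}, Internat. J. Math. 4 (1993).

\bibitem[Ope26]{Ope26} OpenAI, \emph{Numerical semiampleness of nef adjoint divisors}, preprint, October 2026, github.com/openai/math.

\bibitem[PT18]{PT18} M. P\u aun, S. Takayama, \emph{Positivity of twisted relative pluricanonical bundles and their direct images}, J. Algebraic Geom. 27 (2018).

\bibitem[Tak08]{Tak08} S. Takayama, \emph{On the uniruledness of stable base loci}, J. Differential Geom. 78 (2008).

\bibitem[Tos18]{Tos18} V. Tosatti, \emph{Regularity of envelopes in K\"ahler classes}, Math. Res. Lett. 25 (2018).

\bibitem[UY86]{UY86} K. Uhlenbeck, S.-T. Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).

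\bibitem[Wil89]{Wil89} P. M. H. Wilson, \emph{Calabi--Yau manifolds with large Picard number}, Invent. Math. 98 (1989).

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
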